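\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\E}{\mathcal E}
\newcommand{\Pw}{\mathcal P}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\vD}{v_{\mathrm D}}
\newcommand{\Wel}{W_{\mathrm{el}}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Sharp-interface limit for phase separation in simple hyperelastic solids subject to external distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
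We consider a Cahn--Hilliard equation coupled, through a multiplicative swelling law, to a polyconvex solid at finite strain with time-dependent Dirichlet data. The model contains neither a hyperstress nor a viscous stress. We construct global solutions and show that, as the interface width tends to zero, they converge to solutions of a Mullins--Sekerka problem whose Gibbs--Thomson law contains the jump of the Eshelby stress. No convergence of energies is assumed, and the limit interfaces are rectifiable with integer multiplicity. The state at each time is a probability measure on equilibria. The deformation is single-valued if the elastic minimizer is unique or if an arbitrarily small dry friction is present. The main step is an integrality theorem for diffuse interfaces whose capillary stress is balanced by a merely equi-integrable stress. Its proof uses no monotonicity formula.
\end{abstract}

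\noindent\textbf{MSC2020:} 35B25, 35R37, 49Q15, 49Q20, 74B20, 74N20\\
\textbf{Keywords:} Finite-strain elasticity, polyconvexity, Cahn--Hilliard equation, sharp-interface limit, Gibbs--Thomson law, integral varifolds, incremental minimization

\section{Introduction}

A hydrogel can separate into swollen and collapsed regions. The deformations involved are large, and the transition layers are thin compared with the regions they bound. One therefore wants a phase-field model based on finite-strain elasticity, together with its limit for vanishing layer width. Eiter and Schmeller \cite{ES} obtained weak solutions for such a model at fixed width. Following \cite{MR}, they regularize the mechanics by a second-grade energy and a viscous stress, and they point out the sharp-interface limit on a formal level.

In this paper we drop both regularizations and carry out the limit. We keep the multiplicative swelling law and the external distortion of \cite{ES}, and we measure the interfacial energy in the reference configuration. The solid is a simple polyconvex material, for instance of Ogden type, and interpenetration of matter is excluded. We prove global existence for arbitrary data, and convergence to a Mullins--Sekerka problem coupled with nonlinear elasticity. The limit interfaces are integral varifolds.

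Without elasticity, Chen \cite{Chen} proved global convergence to a varifold solution, with no claim of rectifiability. Integrality is known if the chemical potential is bounded in $W^{1,s}$ with $s>d/2$, see \cite{HT,Ton,RT}, or under a bound on the diffuse Willmore energy \cite{RS}. For linear elasticity, weak solutions were constructed in \cite{Garcke}, Garcke and Kwak \cite{GK} extended Chen's theorem to moduli that are equal in both phases, and the smooth regime was treated in \cite{AS}. At finite strain there are static $\Gamma$-convergence results \cite{GKMS} and existence results at fixed width with higher gradients \cite{Rou,ES}. To our knowledge, no sharp-interface limit of the evolution was known at finite strain, and no integrality result was known even for linear elasticity.

The difficulty is that the elastic driving force is of the order of the energy density and is thus only integrable. The first variation of the interface is then the divergence of an $L^1$ field. It need not be a measure, and the monotonicity formulas behind \cite{HT,Ton,RT,RS} are lost. Theorem~\ref{thm:int} shows that equi-integrability is enough. We obtain a lower density bound by testing with fields built from a Monge--Amp\`ere equation on projections of the transition layer. This step is inspired by the projection approach to Michael--Simon inequalities of Almgren and of De~Philippis and Pigati \cite{DP}, and by the compensated integrability inequalities of Alberti and Serre, see \cite{Serre}. Rectifiability and integrality then follow from Allard's strong constancy lemma \cite{Allard}, used as in \cite{DDG}. The blow-up argument for the discrepancy and the bound for the mean chemical potential go back to \cite{Chen}. Equi-integrability comes from the minimality of the deformation, as in \cite{FM,MRS}, and the use of Young measures in time follows \cite{RoSa}.

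The results have the following limits. The Korteweg term of \cite{ES}, which involves the deformed configuration, is not covered. Multiplicities larger than one are not excluded, and no contact angle is derived. Finally, approximations may switch rapidly between several equilibria, so the diffusion equation is in general driven by an average over equilibria, see Remark~\ref{rem:measure}.

\paragraph{Outline}
Section~\ref{sec:main} contains the model and the results. Section~\ref{sec:prelim} collects compactness properties, and Section~\ref{sec:discrete} constructs solutions by incremental minimization. The integrality theorem is proved in Section~\ref{sec:int}, which is independent of the two sections before it. We pass to the limit in Section~\ref{sec:limit}.

\paragraph{Notation}
Throughout, $d\in\{2,3\}$ and $\norm{\cdot}_s$ is the $L^s$ norm. We write $B_\rho$ for a closed ball of radius $\rho$, $|S|$ for Lebesgue measure, $a_+=\max\{a,0\}$, and $\partial^*$ for the reduced boundary. Measures on open subsets of $\R^d$ converge in duality with compactly supported continuous functions. Subsequences are not relabeled.

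\section{Main results}\label{sec:main}

\subsection{The model}

Let $\Omega\subset\R^d$ be a bounded Lipschitz domain and let $\Gamma_{\mathrm D}\subset\partial\Omega$ satisfy $\Hd(\Gamma_{\mathrm D})>0$. The unknowns are the deformation $v$, with gradient $F$, and the phase field $\psi$. The stored energy and its Eshelby stress are
\[
W(F,\psi)=\Wel\big(F/g(\psi)\big),\qquad \Sigma(F,\psi)=W\,I-F^T\partial_FW,
\]
where $g$ measures the swelling. With $f(s)=\frac14(1-s^2)^2$, the interfacial energy density, the discrepancy and the capillary stress are
\[
e_\eps=\frac\eps2|\nabla\psi|^2+\frac{f(\psi)}\eps,\qquad
\xi_\eps=\frac\eps2|\nabla\psi|^2-\frac{f(\psi)}\eps,\qquad
K_\eps=e_\eps I-\eps\nabla\psi\otimes\nabla\psi .
\]
We study the system
\begin{equation}\label{pde}
\partial_t\psi=\Delta\mu,\qquad \mu=-\eps\Delta\psi+\tfrac1\eps f'(\psi)+\partial_\psi W,\qquad \dv\partial_FW=0
\end{equation}
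in $(0,T)\times\Omega$, with $v=\vD(t,\cdot)$ on $\Gamma_{\mathrm D}$ and natural boundary conditions otherwise. Formally, $\psi$ tends to a function $\chi$ with values $\pm1$ as $\eps\to0$. The limit satisfies $\partial_t\chi=\Delta\mu$ and the Gibbs--Thomson law
\begin{equation}\label{GT}
2\mu=\sigma\dv n+n\cdot(\Sigma^+-\Sigma^-)n,\qquad \sigma=\int_{-1}^1\sqrt{2f(s)}\dd s,
\end{equation}
on the interface. Here $n$ is the outer normal of $\{\chi=1\}$, and $\Sigma^\pm$ are the traces from $\{\chi=\pm1\}$.

We also allow for dry friction with a fixed threshold $\delta\in[0,1]$. The system \eqref{pde} is the case $\delta=0$.

\subsection{Assumptions}

\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $\Wel\in C^1(\mathrm{GL}_+(d))$ has the form $\Wel(A)=\alpha|A|^p+W_0(A)$ with $\alpha>0$ and $p>d$. Here $W_0$ is a convex, lower semicontinuous, $[0,\infty]$-valued function of the minors of $A$, and $W_0(A)=\infty$ if and only if $\det A\le0$.
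\item\label{A2} $|\partial_A\Wel(A)A^T|+|A^T\partial_A\Wel(A)|\le C(1+\Wel(A))$ on $\mathrm{GL}_+(d)$.
\item\label{A3} $g\in C^1(\R)$ is positive, and $g'=0$ outside $[-M,M]$ for some $M\geq2$.
\item\label{A4} $\vD\in C^1([0,T]\times\R^d;\R^d)$, the derivatives $\nabla\vD$ and $\partial_t\nabla\vD$ are continuous and bounded, and $\inf\det\nabla\vD>0$.
\end{enumerate}

\begin{remark}
The energy $|A|^p+(\det A)^{-q}$ and the swelling function proposed in \cite{ES} are admissible, for any $p>d$ and $q>0$. No smallness of $\vD$ is required. Integrating \ref{A2} along paths of matrices, as in \cite{Ball02}, gives
\begin{equation}\label{control}
\begin{gathered}
W(A_1FA_2,s')\le C\big(1+W(F,s)\big),\\
|\partial_FW\,F^T|+|\Sigma|+|\partial_\psi W|\le C(1+W)
\end{gathered}
\end{equation}
for all $s,s'\in\R$ and all $A_1,A_2$ in a compact subset of $\mathrm{GL}_+(d)$.
\end{remark}

\subsection{Functional setup}

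As in \cite{FM,ES}, we write $v=\vD(t,y)$ with $y$ in
\[
\Y=\Big\{y\in W^{1,p}(\Omega;\R^d)\ \Big|\ y=\mathrm{id}\text{ on }\Gamma_{\mathrm D},\ \det\nabla y>0\text{ a.e.},\ \int_\Omega\det\nabla y\dd x\le|y(\Omega)|\Big\}.
\]
The last condition means that $y$ is injective a.e., and it is stable under weak convergence \cite{CN}. With $F=\nabla\vD(t,y)\nabla y$, the elastic energy and the power of the distortion are
\[
\E(t,y,\psi)=\int_\Omega W\dd x,\qquad
\Pw(t,y,\psi)=\partial_t\E=\int_\Omega\partial_FW\,F^T:\big[\partial_t\nabla\vD\,(\nabla\vD)^{-1}\big](t,y)\dd x .
\]
We call $y\in\Y$ \emph{stable} for $(t,\psi)$ if
\[
\E(t,y,\psi)\le\E(t,z,\psi)+\delta\norm{z-y}_1\qquad\text{for all }z\in\Y.
\]
For $\delta=0$ this means that $y$ is a global minimizer. Comparing $v$ with $v+s\varphi(v)$ gives the force balance in Cauchy form, up to a force of size $C\delta$:
\[
\Big|\int_\Omega\partial_FW\,F^T:\nabla\varphi(v)\dd x\Big|\le C\delta\int_\Omega|\varphi(v)|\dd x
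\]
for all $\varphi\in C_c^1(\R^d;\R^d)$ that vanish on $v(\Gamma_{\mathrm D})$.

Let $U$ be open and $\chi\in BV(U;\{\pm1\})$. A measure $\lambda$ on $U$ is an \emph{integral interface for} $\chi$ if $\lambda=\sigma\theta\,\Hd\llcorner\mathcal S$, where $\mathcal S\supset U\cap\partial^*\{\chi=1\}$ is countably $(d-1)$-rectifiable and $\theta$ is integer-valued, odd on $\partial^*\{\chi=1\}$ and even elsewhere. We write $n$ for a unit normal of $\mathcal S$.

Let $\eps\in[0,1]$. A triple $(y,\mu,\lambda)$ is an \emph{$\eps$-state} for $(t,\psi)$ if $y$ is stable, $\mu\in H^1(\Omega)$, and
\begin{equation}\label{config}
\Big|\int_\Omega\nabla X:\mathrm dK+\int_\Omega\big[\Sigma:\nabla X-\psi\dv(\mu X)\big]\dd x\Big|\le\delta\int_\Omega|\nabla y||X|\dd x
\end{equation}
for all $X\in C^1_c(\Omega;\R^d)$, where $\lambda$ and $K$ are as follows.
\begin{itemize}
\item If $\eps>0$, then $\psi\in H^1(\Omega)$, $\lambda=e_\eps\dd x$, $K=K_\eps\dd x$, and
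\begin{equation}\label{chem}
\int_\Omega\mu\zeta\dd x=\int_\Omega\eps\nabla\psi\cdot\nabla\zeta+\big(\tfrac1\eps f'(\psi)+\partial_\psi W\big)\zeta\dd x
\quad\text{for all }\zeta\in H^1\cap L^\infty(\Omega).
\end{equation}
\item If $\eps=0$, then $\psi\in BV(\Omega;\{\pm1\})$, $\lambda$ is an integral interface for $\psi$, and $K=(I-n\otimes n)\lambda$.
\end{itemize}
For $\eps=\delta=0$ and $\theta=1$, condition \eqref{config} is the usual weak form of \eqref{GT}.

\subsection{Existence of solutions and sharp-interface limit}

An \emph{$\eps$-solution with initial energy $E^0$} consists of a function $\psi\in C([0,T];L^2(\Omega))\cap H^1(0,T;H^1(\Omega)^*)$ and a measurable family $(\nu_t)$ of probability measures on triples $(y,\mu,\lambda)$ such that:
\begin{enumerate}[label=(\roman*)]
\item For a.a.\ $t$, the measure $\nu_t$ is concentrated on $\eps$-states for $(t,\psi(t))$.
\item $\int_0^T\!\int\norm\mu_{H^1}^2\dd\nu_t\dd t<\infty$, and $\bar\mu(t)=\int\mu\dd\nu_t$ satisfies $\langle\partial_t\psi,\zeta\rangle=-\int_\Omega\nabla\bar\mu\cdot\nabla\zeta\dd x$ for all $\zeta\in H^1(\Omega)$ and a.a.\ $t$.
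\item If $\delta>0$, there is $y\in BV([0,T);L^1(\Omega;\R^d))$ such that the first marginal of $\nu_t$ is the Dirac mass at $y(t)$ for a.a.\ $t$.
\item For a.a.\ $t$, with the variation term omitted if $\delta=0$,
\begin{equation}\label{EDI}
\begin{aligned}
\int\big[\lambda(\Omega)+\E(t,y,\psi(t))\big]\dd\nu_t&+\frac12\int_0^t\!\!\int\norm{\nabla\mu}_2^2\dd\nu_s\dd s+\delta\operatorname{Var}(y;[0,t])\\
&\le E^0+\int_0^t\!\!\int\Pw(s,y,\psi(s))\dd\nu_s\dd s .
\end{aligned}
\end{equation}
\end{enumerate}

\begin{theorem}[Existence]\label{thm:ex}
Assume \ref{A1}--\ref{A4}, and let $\eps\in(0,1]$ and $\psi^0\in H^1(\Omega)$. Then there is an $\eps$-solution with $\psi(0)=\psi^0$ and $E^0=\int_\Omega e_\eps(\psi^0)\dd x+\min_\Y\E(0,\cdot,\psi^0)$. If $\delta>0$, or if $\E(t,\cdot,\psi(t))$ has only one minimizer for a.a.\ $t$, then $\nu_t$ is a Dirac mass for a.a.\ $t$.
\end{theorem}

\begin{theorem}[Sharp-interface limit]\label{thm:lim}
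Assume \ref{A1}--\ref{A4}. Let $0<\eps_k\to0$, and let $(\psi_k,\nu^k)$ be $\eps_k$-solutions with initial energies $E_k^0\to E^0<\infty$. Assume that the mean values of $\psi_k(0)$ lie in a compact subset of $(-1,1)$. Then there are a subsequence and a $0$-solution $(\chi,\nu)$ with initial energy $E^0$ such that
\[
\psi_k\to\chi\ \text{ in }C([0,T];L^2(\Omega)),\qquad \nu^k_t\dd t\to\nu_t\dd t\ \text{ narrowly.}
\]
Here $y$ carries the norm topology of $W^{1,p}$, $\mu$ that of $L^2$, and $\lambda$ the weak$^*$ topology.

In particular, for every nonconstant $\chi^0\in BV(\Omega;\{\pm1\})$ there is a $0$-solution with $\chi(0)=\chi^0$ and $E^0=\sigma\Hd(\Omega\cap\partial^*\{\chi^0=1\})+\min_\Y\E(0,\cdot,\chi^0)$.
\end{theorem}

\begin{remark}\label{rem:measure}
The measure $\nu_t$ only records oscillations in time between equilibria. It involves no microstructure or concentration of the deformation gradient, since each point it charges satisfies the stationary conditions exactly. In Theorem~\ref{thm:lim} we do not exclude oscillations of $(\mu,\lambda)$, even if $\delta>0$.
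\end{remark}

Theorem~\ref{thm:lim} rests on the following result, which does not refer to elasticity. We write $e_k,\xi_k,K_k$ for the quantities associated with $\eps_k$ and $\psi_k$.

\begin{theorem}[Integrality]\label{thm:int}
Let $U\subset\R^d$ be bounded and open, let $\eps_k\to0$, and let $\psi_k\in H^1(U)$ be bounded in $L^\infty(U)$ with $\sup_k\int_Ue_k\dd x<\infty$. Assume that, in the sense of distributions,
\begin{align}
-\eps_k\Delta\psi_k+\tfrac1{\eps_k}f'(\psi_k)&=h_k,\label{AC}\\
\dv K_k&=\dv G_k+r_k,\label{stress}
\end{align}
where $(h_k)$, $(G_k)$, $(r_k)$ are bounded in $L^1(U)$, and $(h_k)$, $(G_k)$ are equi-integrable. If $\psi_k\to\chi$ in $L^1(U)$ and $e_k\dd x\wto\lambda$, then $\lambda$ is an integral interface for $\chi$. Moreover,
\[
K_k\dd x\wto(I-n\otimes n)\lambda,\qquad \xi_k\to0\ \text{ in }L^1_{\mathrm{loc}}(U).
\]
\end{theorem}

\begin{remark}
If $(h_k)$ is bounded in $W^{1,1}(U)$, then \eqref{stress} holds locally with $G_k=h_k\psi_kI$ and $r_k=-\psi_k\nabla h_k$. For uniformly bounded phase fields, Theorem~\ref{thm:int} thus extends the integrality result of \cite{Ton} from exponents $s>d/2$ to $s=1$.
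\end{remark}

\section{Preliminary results}\label{sec:prelim}

We first show that stability gives strong compactness.

\begin{lemma}\label{lem:comp}
Let $t_k\to t$ and $\psi_k\to\psi$ in $L^2(\Omega)$.
\begin{enumerate}[label=(\alph*)]
\item If $y_k\in\Y$ and $\E(t_k,y_k,\psi_k)$ is bounded, then a subsequence converges weakly in $W^{1,p}$ to some $y\in\Y$, and $\E(t,y,\psi)\le\liminf\E(t_k,y_k,\psi_k)$.
\item If $y_k$ is stable for $(t_k,\psi_k)$, then its energy is bounded by a constant depending only on the data. A subsequence converges strongly in $W^{1,p}$ to a deformation $y$ that is stable for $(t,\psi)$. Along it, $W$, $\Sigma$ and $\partial_\psi W$ converge in $L^1(\Omega)$, and $\Pw(s_k,y_k,\psi_k)\to\Pw(s,y,\psi)$ whenever $s_k\to s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By coercivity, a subsequence converges weakly and uniformly to some $y$. Then $\vD(t_k,y_k)\wto\vD(t,y)$ in $W^{1,p}$, so the minors of $F_k$ converge weakly in $L^{p/d}$, see \cite{Ball77}. Since $1/g(\psi_k)$ is bounded and converges in measure, the minors of $A_k=F_k/g(\psi_k)$ converge weakly in $L^1$ to those of $A=F/g(\psi)$. Hence both $\int|A_k|^p$ and $\int W_0(A_k)$ are lower semicontinuous. In particular $\det\nabla y>0$ a.e., and $y\in\Y$.

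(b) Comparison with $z=\mathrm{id}$ gives the bound. Let $y$ be as in (a), and let $z\in\Y$ have finite energy. By \eqref{control} and dominated convergence, $\E(t_k,z,\psi_k)\to\E(t,z,\psi)$. Thus
\[
\E(t,y,\psi)\le\limsup_{k\to\infty}\E(t_k,y_k,\psi_k)\le\E(t,z,\psi)+\delta\norm{z-y}_1 .
\]
So $y$ is stable, and the choice $z=y$ shows that the energies converge. Both parts of the energy then converge separately. Hence $A_k\to A$ in $L^p$, and $y_k\to y$ in $W^{1,p}$. The nonnegative functions $\Wel(A_k)$ converge in measure and their integrals converge, so they converge in $L^1$. The remaining claims follow from \eqref{control} and Vitali's theorem.
\end{proof}

For a compact set $\mathcal C\subset L^2(\Omega)$, it follows that
\[
\mathcal K(\mathcal C)=\{(t,\psi,y)\mid t\in[0,T],\ \psi\in\mathcal C,\ y\text{ is stable for }(t,\psi)\}
\]
is compact and that $\E$ is continuous on it. Moreover, $(s,t,\psi,y)\mapsto\Pw(s,y,\psi)$ is continuous on $[0,T]\times\mathcal K(\mathcal C)$ and bounded independently of $\mathcal C$.

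We use the following facts from \cite{Mod87}. If $\eps_k\to0$ and $\int_\Omega e_k\dd x$ is bounded, then a subsequence of $(\psi_k)$ converges in $L^2$ to some $\chi\in BV(\Omega;\{\pm1\})$. Every limit of $e_k\dd x$ dominates $\sigma\Hd\llcorner\partial^*\{\chi=1\}$. Conversely, each such $\chi$ is the limit of a sequence whose energies tend to $\sigma\Hd(\Omega\cap\partial^*\{\chi=1\})$.

\begin{lemma}\label{lem:bounds}
Let $\eps\in(0,1]$, and let $(y,\mu,\lambda)$ be an $\eps$-state for $(t,\psi)$ with $\lambda(\Omega)\le E$.
\begin{enumerate}[label=(\alph*)]
\item $\norm\psi_\infty\le M+C\norm\mu_{H^1}$, where $C$ is independent of $\eps$.
\item $\norm\mu_{H^1}\le C(1+\norm{\nabla\mu}_2)$, where $C$ depends on $E$ and $\eps$. If the mean of $\psi$ lies in a fixed compact subset of $(-1,1)$, then $C$ is uniform for small $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $l\geq M$ we test \eqref{chem} with truncations of $w=(\psi-l)_+$. On $\{\psi>l\}$ we have $\partial_\psi W=0$ and $f'(\psi)\geq w$. Using $\norm w_3^2\le\norm w_2\norm w_6$, we get
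\[
c\norm w_3^2\le\eps\norm{\nabla w}_2^2+\tfrac1\eps\norm w_2^2\le\norm\mu_6\norm w_3\,|\{\psi>l\}|^{1/2}.
\]
Hence $(l'-l)^3|\{\psi>l'\}|\le C\norm\mu_6^3|\{\psi>l\}|^{3/2}$ for $l'>l$, and Stampacchia's iteration gives the upper bound. The lower bound is analogous.

(b) By Poincar\'e's inequality it suffices to bound the mean $m$ of $\mu$. For fixed $\eps$ we take $\zeta=1$ in \eqref{chem}. If the uniform bound failed, there would be states with $\eps_k\to0$ and $|m_k|/(1+\norm{\nabla\mu_k}_2)\to\infty$. A subsequence of $(\psi_k)$ converges to a nonconstant $\chi$, so there is $X\in C_c^1(\Omega;\R^d)$ with $\int\chi\dv X\neq0$. But \eqref{config} gives $|m_k\int\psi_k\dv X|\le C(1+\norm{\nabla\mu_k}_2)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:young}
Let $Z$ be a compact metric space. Let $\gamma_k$ be measures on $Z\times L^2(\Omega)$, concentrated on sets $\mathcal G_k$, with $\int(1+\norm\mu_{H^1}^2)\dd\gamma_k\le C$. Then a subsequence converges narrowly to a measure $\gamma$, and $\gamma$-a.e.\ point is the limit of points $(z_k,\mu_k)\in\mathcal G_k$ with $\sup_k\norm{\mu_k}_{H^1}<\infty$. For continuous $\varphi\ge0$ on $Z$,
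\[
\int\varphi\mu\dd\gamma_k\wto\int\varphi\mu\dd\gamma\ \text{ in }H^1(\Omega),\qquad
\int\varphi\norm{\nabla\mu}_2^2\dd\gamma\le\liminf_{k\to\infty}\int\varphi\norm{\nabla\mu}_2^2\dd\gamma_k .
\]
\end{lemma}

\begin{proof}
The sets $Z_L=Z\times\{\norm\mu_{H^1}\le L\}$ are compact, and their complements have $\gamma_k$-measure at most $CL^{-2}$. Along a subsequence, $\gamma_k\to\gamma$ and $\gamma_k\llcorner Z_L\to\gamma^L\le\gamma$ for all $L\in\mathbb N$, and $\gamma-\gamma^L$ has mass at most $CL^{-2}$. So $\gamma$-a.e.\ point lies in the support of some $\gamma^L$, and is therefore a limit of points of $\mathcal G_k\cap Z_L$. The last two claims follow from uniform integrability and lower semicontinuity.
\end{proof}

\section{The time-discretized system}\label{sec:discrete}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
\emph{Step 1: Discrete states.}
Let $\tau=T/J$, $t_j=j\tau$ and $\psi_0=\psi^0$, and let $y_0$ minimize $\E(0,\cdot,\psi^0)$. For $j=1,\dots,J$, let $(y_j,\psi_j)$ minimize
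\[
\int_\Omega e_\eps(\psi)\dd x+\E(t_j,y,\psi)+\frac1{2\tau}\norm{\nabla(-\Delta)^{-1}(\psi-\psi_{j-1})}_2^2+\delta\norm{y-y_{j-1}}_1
\]
among all $y\in\Y$ and all $\psi\in H^1(\Omega)$ with the same mean as $\psi^0$. Here $\Delta$ is the Neumann Laplacian. Minimizers exist by Lemma~\ref{lem:comp}(a), and $y_j$ is stable by the triangle inequality. Define $\mu_j$ by $\Delta\mu_j=(\psi_j-\psi_{j-1})/\tau$, with the additive constant chosen such that \eqref{chem} holds for $\zeta=1$. Varying $\psi$ gives \eqref{chem} for all $\zeta$.

For $X\in C_c^1(\Omega;\R^d)$ let $\Phi_s=\mathrm{id}+sX$. We compare with $(y_j\circ\Phi_s^{-1},\psi_j\circ\Phi_s^{-1}+c(s))$, where the constant $c(s)$ restores the mean. After a change of variables, \eqref{control} allows us to differentiate at $s=0$. The first two terms of the functional contribute $\int(K_\eps+\Sigma):\nabla X+c'(0)\int\mu_j$. The third contributes $\int\mu_j(\nabla\psi_j\cdot X-c'(0))$. The fourth changes by at most $\delta|s|\int|\nabla y_j||X|+o(s)$. This proves \eqref{config}. With $\lambda_j=e_\eps(\psi_j)\dd x$, the triple $(y_j,\mu_j,\lambda_j)$ is thus an $\eps$-state for $(t_j,\psi_j)$.

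\emph{Step 2: A priori bounds.}
Let $E_j=\lambda_j(\Omega)+\E(t_j,y_j,\psi_j)$. Comparison with $(y_{j-1},\psi_{j-1})$ gives
\begin{equation}\label{dEDI}
E_j+\frac\tau2\norm{\nabla\mu_j}_2^2+\delta\norm{y_j-y_{j-1}}_1\le E_{j-1}+\int_{t_{j-1}}^{t_j}\Pw(s,y_{j-1},\psi_{j-1})\dd s .
\end{equation}
The integrand on the right is uniformly bounded. With Lemma~\ref{lem:bounds}(b), we find that $\max_jE_j$, $\tau\sum_j\norm{\mu_j}_{H^1}^2$ and $\delta\sum_j\norm{y_j-y_{j-1}}_1$ are bounded independently of $\tau$. So all $\psi_j$ lie in a compact set $\mathcal C\subset L^2(\Omega)$. Their piecewise affine interpolants are bounded in $H^1(0,T;H^1(\Omega)^*)$, and a subsequence converges in $C([0,T];L^2(\Omega))$ to some $\psi$.

\emph{Step 3: Passage to the limit.}
We apply Lemma~\ref{lem:young} to the measures that put mass $\tau$ at each point $(t_j,\psi_j,y_j,\lambda_j,\mu_j)$, $j=1,\dots,J$. Here $Z$ is the product of $\mathcal K(\mathcal C)$ with a weak$^*$ compact set of measures. The time marginal of the limit $\gamma$ is Lebesgue measure, and the phase-field coordinate equals $\psi(t)$ $\gamma$-a.e. Disintegration in $t$ defines $\nu_t$. The diffusion equation is linear, so (ii) follows from Lemma~\ref{lem:young}. If $\delta>0$, Helly's theorem gives pointwise convergence of the piecewise constant interpolants of $(y_j)$, and hence (iii).

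For (iv), we sum \eqref{dEDI}, multiply by a nonnegative continuous function of time and integrate. The power term converges because $\Pw$ is uniformly continuous on $[0,T]\times\mathcal K(\mathcal C)$. All terms on the left are lower semicontinuous. This gives \eqref{EDI} for a.a.\ $t$.

\emph{Step 4: Identification of the states.}
By Lemma~\ref{lem:young}, $\gamma$-a.e.\ point is the limit of $\eps$-states $(y_k,\mu_k,\lambda_k)$ for $(t_k,\psi_k)$ with $\mu_k$ bounded in $H^1$. By Lemma~\ref{lem:bounds}(a), $\psi_k$ is bounded in $H^1\cap L^\infty$. By Lemma~\ref{lem:comp}(b), the limit deformation is stable and \eqref{chem} passes to the limit. Testing \eqref{chem} with $\psi_k-\psi(t)$ shows that $\psi_k\to\psi(t)$ in $H^1$. This identifies $\lambda$ and gives \eqref{config}, which proves (i). Finally, $(\mu,\lambda)$ is determined by $(t,\psi,y)$, and the last assertion of the theorem follows.
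\end{proof}

\section{Integrality of the limit interface}\label{sec:int}

In this section the assumptions of Theorem~\ref{thm:int} are in force. We often omit the index $k$. It suffices to prove the theorem along a subsequence, so we may assume that
\[
\eps\nabla\psi\otimes\nabla\psi\dd x\wto q\lambda,\qquad |r_k|\dd x\wto\varrho,\qquad
(|G_k|+|h_k|-\Lambda)_+\wto\beta_\Lambda\ \text{ in }L^1(U)
\]
for all $\Lambda\in\mathbb N_0$. The matrix field $q$ is symmetric and nonnegative. By equi-integrability, $\beta_\Lambda$ decreases to $0$ in $L^1(U)$. We may also assume that $G_k\wto G$ in $L^1(U)$ and that $r_k\dd x\wto r$ as measures. Then
\begin{equation}\label{limstress}
\dv\big((I-q)\lambda\big)=\dv G+r .
\end{equation}

\subsection{The transition layer}

We cover $\R^d$ by a grid of closed cubes of side $\eps_k$. Most of the energy is carried by $O(\eps_k^{1-d})$ of them.

\begin{lemma}\label{lem:cover}
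For every small $\kappa>0$ there are unions $A_k$ of grid cubes such that, for all nonnegative $\eta\in C_c^1(U)$,
\[
\limsup_{k\to\infty}\int_{U\setminus A_k}\eta e_k\dd x\le C\kappa\int\eta\dd\lambda,\qquad
\limsup_{k\to\infty}\frac1{\eps_k}\int_{A_k}\eta\dd x\le C_\kappa\int\eta\dd\lambda .
\]
The constant $C$ is independent of $\kappa$.
\end{lemma}

\begin{proof}
Call a cube $Q$ \emph{quiet} if the concentric cube $3Q$ lies in $U$ and $\int_{3Q}e\le\kappa\eps^{d-1}$. Otherwise call it \emph{active}. Let $A_k$ consist of the cubes within distance $\eps/\kappa$ of an active cube. Counting the active cubes near the support of $\eta$ gives the second estimate.

Let $Q$ be quiet. We have $f(s)\geq\frac14(|s|-1)^2$. The Poincar\'e and Sobolev inequalities on the rescaled cube $3Q$ therefore yield a sign $s_Q\in\{\pm1\}$ such that $w=\psi-s_Q$ satisfies
\begin{equation}\label{quiet}
\int_{3Q}\eps|\nabla\psi|^2+\frac{w^2}\eps\dd x\le C\int_{3Q}e\dd x,\qquad
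\int_{3Q}\frac{w^4}\eps\dd x\le C\kappa\int_{3Q}e\dd x .
\end{equation}
For small $\kappa$, quiet cubes that touch have the same sign. Moreover, $f'(\psi)w=2w^2+3s_Qw^3+w^4\geq w^2-\frac54w^4$ and $f(\psi)\le2w^2+\frac12w^4$. Hence
\[
\tfrac12e\le\eps|\nabla\psi|^2+\tfrac1\eps f'(\psi)w+\tfrac2\eps w^4 .
\]
Let $\zeta$ be the minimum of $1$ and $\kappa/\eps$ times the distance to the active cubes. Testing \eqref{AC} with $\eta\zeta^2w$ gives
\[
\frac12\int\eta\zeta^2e\dd x\le\sum_{Q\text{ quiet}}\int_Q\eta|h||w|+(2\kappa\eta+\eps|\nabla\eta|)|w||\nabla\psi|+\frac2\eps\eta w^4\dd x .
\]
By \eqref{quiet}, the bounded function $w$ tends to $0$ in measure on the union of the quiet cubes. Since $(h_k)$ is equi-integrable, the first term tends to $0$. By \eqref{quiet} again, the other terms sum to at most $C\kappa\int\eta\dd\lambda+o(1)$. As $\zeta=1$ outside $A_k$, the first estimate follows.
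\end{proof}

\begin{lemma}\label{lem:disc}
We have $(\xi_k)_+\to0$ in $L^1_{\mathrm{loc}}(U)$. In particular, $\tr q\le1$ $\lambda$-a.e.
\end{lemma}

\begin{proof}
Let $Q$ be the unit cube centered at $0$, and let $a>0$. We claim that there is $R$ such that every $u\in H^1(B_R)$ with $|u|\le\sup_k\norm{\psi_k}_\infty$ and $\tilde h=-\Delta u+f'(u)\in L^1(B_R)$ satisfies
\begin{equation}\label{modica}
\int_Q\big(\tfrac12|\nabla u|^2-f(u)\big)_+\dd x\le a+R\int_{B_R}|\tilde h|\dd x .
\end{equation}
Testing with $u$ times a cut-off function gives $\int_{B_\rho}|\nabla u|^2\le C_\rho(1+\int_{B_{2\rho}}|\tilde h|)$. If \eqref{modica} failed for functions $u_j$ with $R=j\to\infty$, we would therefore have $\int_{B_j}|\tilde h_j|\to0$. A subsequence converges weakly in $H^1_{\mathrm{loc}}(\R^d)$ to a bounded entire solution of $\Delta u=f'(u)$. Testing with $u_j-u$ times a cut-off function shows that the convergence is strong. By Modica's theorem \cite{Mod85}, every such solution satisfies $\frac12|\nabla u|^2\le f(u)$. This contradiction proves the claim.

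We rescale \eqref{modica} and sum over the cubes of $A_k$. Near the support of $\eta$, the $R\eps$-neighborhood of $A_k$ has measure $O(\eps)$, so the contribution of $h_k$ tends to $0$. Outside $A_k$ we use $\xi\le e$. By Lemma~\ref{lem:cover},
\[
\limsup_{k\to\infty}\int\eta(\xi_k)_+\dd x\le(aC_\kappa+C\kappa)\int\eta\dd\lambda .
\]
Let $a\to0$ and then $\kappa\to0$. The bound on $q$ follows from $\eps|\nabla\psi|^2=e+\xi$.
\end{proof}

\subsection{A lower density bound}

The next lemma provides small monotone Lipschitz fields that expand a given small set.

\begin{lemma}\label{lem:field}
Let $\ell\geq1$, and let $E\subset B_1\subset\R^\ell$ be compact. There is a Lipschitz map $Y\colon B_1\to\R^\ell$ with symmetric gradient such that
\[
0\le\nabla Y\le I\ \text{ a.e.},\qquad \dv Y\geq\tfrac12\ \text{ a.e.\ in }E,\qquad |Y|\le C|E|^{1/(2\ell)} .
\]
\end{lemma}

\begin{proof}
We use the following facts on Alexandrov solutions, see \cite{Fig,McC}. For measurable $b$ with $0\le b\le1$, there is a unique convex $u\in C(B_2)$ with $u=0$ on $\partial B_2$ and Monge--Amp\`ere measure $b\dd z$. It depends continuously on $b\in L^1(B_2)$ and satisfies $\frac12(|z|^2-4)\le u\le0$ and $\norm u_\infty\le C\norm b_1^{1/\ell}$. At a.e.\ point, $u$ is twice differentiable with $\det\nabla^2u=b$.

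We may assume $|E|>0$. Choose $\phi\in C_c(\R^\ell;[0,1])$ with $\phi=1$ on $E$ and $\int\phi\le2|E|$. The convex functions $u$ with $\frac12(|z|^2-4)\le u\le0$ form a compact convex subset of $C(B_2)$. Map such a $u$ to the solution with $b(z)=\phi(z+\nabla u(z))$. This map is continuous, because uniform convergence of convex functions implies a.e.\ convergence of their gradients. By Schauder's theorem it has a fixed point $u$. The map $z\mapsto z+\nabla u(z)$ does not decrease distances, so $\norm b_1\le\int\phi$. Hence $\norm u_\infty\le C|E|^{1/\ell}$.

For $x\in\R^\ell$, let $P(x)$ be the minimizer of $u(z)+\frac12|z-x|^2$ over $z\in B_2$, and set $Y(x)=x-P(x)$. Then $Y$ is the gradient of the Moreau envelope of $u$, so $\nabla Y$ is symmetric and $0\le\nabla Y\le I$. For $x\in B_1$, comparison with $z=x$ gives $|Y(x)|^2\le2\norm u_\infty$.

Let $N\supset\partial B_2$ be a Borel null set outside of which $u$ is twice differentiable with $\det\nabla^2u=b$. By the area formula, $\det\nabla P=0$ a.e.\ in $P^{-1}(N)$, so there $\nabla Y$ has the eigenvalue $1$. If $x\in E$ and $z=P(x)\notin N$, then $x=z+\nabla u(z)$ and thus $\det\nabla^2u(z)=1$. Consequently $\nabla Y(x)=\nabla^2u(z)(I+\nabla^2u(z))^{-1}$ has an eigenvalue that is at least $\frac12$.
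\end{proof}

\begin{lemma}\label{lem:density}
For $\lambda$-a.e.\ $x_0$ we have $\liminf_{\rho\to0}\rho^{1-d}\lambda(B_\rho(x_0))>0$. In particular, $\lambda$ is concentrated on a set of $\sigma$-finite $\Hd$-measure and is singular with respect to Lebesgue measure.
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that for every $a>0$ there is $\Theta_a>0$ with the following property. If $B_\rho\subset U$ and $\Theta:=\rho^{1-d}\lambda(B_\rho)\le\Theta_a$, then for all $\Lambda\in\mathbb N$,
\begin{equation}\label{MS}
\lambda(B_{\rho/2})\le a\big(\lambda(B_\rho)+\Lambda\rho^d\big)+C\int_{B_\rho}\beta_\Lambda\dd x+C\rho\,\varrho(B_\rho),
\end{equation}
where $C$ depends only on $d$.

Let the ball be centered at $0$. Choose a cut-off function $\eta$ with support in $B_{3\rho/4}$, with $\eta=1$ near $B_{\rho/2}$ and $|\nabla\eta|\le C/\rho$. Let $\pi_i$ be the orthogonal projection onto $\{x_i=0\}$, and set $E_i=\pi_i(A_k\cap B_{3\rho/4})$. Each cube projects onto a set of area $\eps^{d-1}$, so Lemma~\ref{lem:cover} gives $\Hd(E_i)\le C_\kappa\lambda(B_\rho)+o(1)$. Let $Y_i$ be the field in $\{x_i=0\}$ obtained for $E_i$ from Lemma~\ref{lem:field} by scaling. Then $V=\sum_iY_i\circ\pi_i$ satisfies
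\[
0\le\nabla V\le d\,I,\qquad |V|\le\omega\rho,\qquad \omega=C_\kappa\Theta^{1/(2d-2)}+o(1).
\]
We may assume $\omega\le1$. Let $\mathsf n$ be a unit vector with $\nabla\psi=|\nabla\psi|\mathsf n$. Then $K=e(I-\mathsf n\otimes\mathsf n)-\xi\,\mathsf n\otimes\mathsf n$. The matrix $\nabla(Y_i\circ\pi_i)$ is nonnegative and annihilates the $i$-th coordinate vector. Therefore
\[
(I-\mathsf n\otimes\mathsf n):\nabla(Y_i\circ\pi_i)\geq\mathsf n_i^2\,(\dv Y_i)\circ\pi_i .
\]
Summing over $i$, we obtain $K:\nabla V\geq\frac12e\,\mathbf 1_{A_k}-d\,\xi_+$ a.e.\ in $B_{3\rho/4}$.

We test \eqref{stress} with the Lipschitz field $X=\eta V$. It satisfies $|\nabla X|\le C$. Since $|\nabla V|\le\dv V$, an integration by parts also gives $\int|\nabla X|\le C\omega\rho^d$. Splitting $|G_k|\le\Lambda+(|G_k|-\Lambda)_+$, we find
\[
\frac12\int_{A_k}\eta e\dd x\le C\Lambda\omega\rho^d+C\int_{B_{3\rho/4}}\xi_++\omega e+(|G_k|-\Lambda)_++\rho|r_k|\dd x .
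\]
We let $k\to\infty$, using Lemma~\ref{lem:disc}. By Lemma~\ref{lem:cover}, the part of $\int\eta e$ outside $A_k$ contributes at most $C\kappa\lambda(B_\rho)$. Choosing first $\kappa$ and then $\Theta_a$ small proves \eqref{MS}.

\emph{Step 2.} We use Besicovitch's differentiation theorem for balls centered at $x_0$. For $\lambda$-a.e.\ $x_0$, the quotients of $\rho^d$, $\varrho(B_\rho)$ and $\int_{B_\rho}\beta_\Lambda$ by $\lambda(B_\rho)$ have finite limits as $\rho\to0$. The last limit decreases in $\Lambda$, and its $\lambda$-integral is at most $\norm{\beta_\Lambda}_1$. So it tends to $0$ as $\Lambda\to\infty$, for $\lambda$-a.e.\ $x_0$.

Fix such a point, and choose first $\Lambda$ large and then $a$ small. By \eqref{MS}, for all sufficiently small $\rho$,
\[
\lambda(B_\rho)\le\Theta_a\rho^{d-1}\quad\Longrightarrow\quad\lambda(B_{\rho/2})\le2^{-d-1}\lambda(B_\rho).
\]
The hypothesis is then inherited by $\rho/2$. If it held for one small $\rho$, iteration would give $\lambda(B_{2^{-j}\rho})\le2^{-j(d+1)}\lambda(B_\rho)$ for all $j$. This contradicts the boundedness of $\rho^d/\lambda(B_\rho)$. Hence the lower density at $x_0$ is at least $\Theta_a$. The last assertions follow from the standard density estimates \cite[Ch.~6]{Mat}.
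\end{proof}

\subsection{Rectifiability}

We recall Allard's lemma \cite{Allard}, see also \cite{DDG}, with its short proof.

\begin{lemma}\label{lem:allard}
Let $m_j\geq0$, $R_j$ and $z_j$ be bounded in $L^1(\R^\ell)$ and supported in a fixed ball. If $\nabla m_j=\dv R_j+z_j$ and $\norm{R_j}_1\to0$, then $(m_j)$ is precompact in $L^1(\R^\ell)$.
\end{lemma}

\begin{proof}
Convolution with the gradient of the fundamental solution of the Laplacian gives $m_j=m_j'+m_j''$. The part $m_j''$ coming from $z_j$ is precompact in $L^1_{\mathrm{loc}}$. The part $m_j'$ is a Calder\'on--Zygmund transform of $R_j$. It tends to $0$ in distributions and, by the weak $L^1$ estimate, in measure. Its negative part is bounded by $|m_j''|$ and thus tends to $0$ in $L^1_{\mathrm{loc}}$. Testing with nonnegative functions shows the same for its positive part.
\end{proof}

\begin{lemma}\label{lem:rect}
We have $\lambda=\vartheta\Hd\llcorner\mathcal S$ with $\mathcal S$ countably $(d-1)$-rectifiable, and $q=n\otimes n$ $\lambda$-a.e. Moreover, $\xi_k\to0$ in $L^1_{\mathrm{loc}}(U)$.
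\end{lemma}

\begin{proof}
Let $\pi\colon\R^d\to\R^\ell$ be linear, and let $N$ be a Borel set such that $\pi(N)$ is a Lebesgue null set. We claim that
\begin{equation}\label{proj}
\pi\,(I-q(x_0))\ \text{ is not surjective for $\lambda$-a.e.\ }x_0\in N .
\end{equation}
By Lemma~\ref{lem:density}, we may assume that $x_0$ is a Lebesgue point of $q$ and of $\mathbf 1_N$ with respect to $\lambda$, that $\int_{B_\rho}|G|+\rho|r|(B_\rho)=o(\lambda(B_\rho))$, and that $\rho^d=O(\lambda(B_\rho))$. The last property provides radii $\rho_j\to0$ with $\lambda(B_{2\rho_j})\le2^{d+1}\lambda(B_{\rho_j})$.

Let $\lambda_j$ be the image of $\lambda\llcorner N$ under $x\mapsto(x-x_0)/\rho_j$, divided by $\lambda(B_{\rho_j})$. Take a cut-off function $\eta\geq\mathbf 1_{B_1}$ supported in $B_2$, and set $m_j=\pi_\#(\eta\lambda_j)$. These measures are singular and have mass at least $1-o(1)$.

Suppose that $\pi(I-q(x_0))L=I$ for some linear map $L$. Then $(I-q(x_0)):\nabla(LY\circ\pi)=(\dv Y)\circ\pi$ for every smooth field $Y$ on $\R^\ell$. Testing the rescaled equation \eqref{limstress} with $\eta\,LY\circ\pi$ gives $\nabla m_j=\dv R_j+z_j$, where $R_j$ and $z_j$ are measures with $|R_j|(\R^\ell)\to0$ and $|z_j|(\R^\ell)\le C$. Since $m_j$ is singular, we can mollify it at so small a scale that the resulting functions tend to $0$ in measure. By Lemma~\ref{lem:allard} they tend to $0$ in $L^1$. This contradicts the lower bound for the mass and proves \eqref{proj}.

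First take $\pi=\mathrm{id}$ and a Lebesgue null set $N$ that carries $\lambda$. Then $q$ has the eigenvalue $1$. Since $q\geq0$ and $\tr q\le1$, it follows that $q=n\otimes n$ for a unit vector field $n$. Thus $\xi_k\dd x\wto(\tr q-1)\lambda=0$, and Lemma~\ref{lem:disc} gives $\xi_k\to0$ in $L^1_{\mathrm{loc}}$.

Next let $N$ be $\Hd$-null, or purely unrectifiable with $\Hd(N)<\infty$. By the Besicovitch--Federer theorem \cite[Thm.~18.1]{Mat}, the projection of $N$ onto almost every hyperplane is null. Choose $d$ such hyperplanes with linearly independent normals. By \eqref{proj}, $n(x_0)$ is orthogonal to all these normals for $\lambda$-a.e.\ $x_0\in N$. Hence $\lambda(N)=0$. Together with Lemma~\ref{lem:density}, this shows that $\lambda=\vartheta\Hd\llcorner\mathcal S$ with $\mathcal S$ rectifiable.

Finally, blowing up \eqref{limstress} at a typical point with tangent plane $\Pi$ gives $\int_\Pi(I-n\otimes n):\nabla X\dd\Hd=0$ for all test fields $X$. So $n$ is normal to $\Pi$.
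\end{proof}

\subsection{Integer multiplicity}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
We have $\lambda\geq\sigma\Hd\llcorner\partial^*\{\chi=1\}$. In view of Lemma~\ref{lem:rect}, it remains to show that $\vartheta/\sigma$ is an integer of the stated parity.

\emph{Step 1: Blow-up.}
At $\lambda$-a.e.\ $x_0$ the following holds. The measure $\lambda$ has the tangent plane $n(x_0)^\perp$ with density $\vartheta=\vartheta(x_0)$, the point $x_0$ is a Lebesgue point of $q$, and $\int_{B_\rho}\beta_0+\rho\,\varrho(B_\rho)=o(\rho^{d-1})$. By Federer's theorem \cite[Thm.~3.61]{AFP}, the blow-ups of $\chi$ converge to a function $\chi_0$ that is constant on either side of this plane and jumps if and only if $x_0\in\partial^*\{\chi=1\}$.

Fix such a point and choose coordinates $x=(x',x_d)$ in which the plane is $\{x_d=0\}$. Rescaling and passing to a diagonal sequence, we obtain new solutions of \eqref{AC} and \eqref{stress} with $\eps\to0$ such that, locally in $\R^d$,
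\begin{gather*}
e\dd x\wto\vartheta\,\Hd\llcorner\{x_d=0\},\\
\eps|\nabla'\psi|^2+|\xi|+|h|+|G|+|r|+|\psi-\chi_0|\to0\quad\text{in }L^1 .
\end{gather*}

\emph{Step 2: Choice of a column.}
Let $\eta$ be a cut-off function with $\eta=1$ on $[-1,1]^d$, and set $m(x')=\int\eta e\dd x_d$. We test \eqref{stress} with $\eta\,(Y(x'),0)$. The tangential block of $K$ equals $eI$ up to an error that tends to $0$ in $L^1$. Hence Lemma~\ref{lem:allard} applies, and $m\to\vartheta\eta(\cdot,0)$ strongly in $L^1$. Consequently the function
\[
x'\mapsto\Big|\int_{-1}^1e\dd x_d-\vartheta\Big|+\int_{-1}^1\eps|\nabla'\psi|^2+|\xi|+|h|+|\psi-\chi_0|+e\,\mathbf 1_{\{|x_d|>1/2\}}\dd x_d
\]
tends to $0$ in $L^1((-1,1)^{d-1})$. We choose $(d-1)$-dimensional cubes of side $\eps$ on which its mean value tends to $0$.

We rescale the column over such a cube by $1/\eps$. This gives a function $u$ on $Q'\times\mathcal I$, where $Q'$ is a unit cube and $\mathcal I=(-1/\eps,1/\eps)$. Fix $\phi\in C_c^\infty(Q')$ with $\phi\geq0$ and $\int\phi=1$, and set $w(s)=\int_{Q'}u(x',s)\phi(x')\dd x'$. By Poincar\'e's inequality, $\norm{u-w}_2\le C\norm{\nabla'u}_2\to0$. The functions $f'$ and $\sqrt f$ are locally Lipschitz. Averaging \eqref{AC} against $\phi$ and using that the discrepancy vanishes, we obtain
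\begin{equation}\label{ode}
\begin{gathered}
w''=f'(w)+b_1+b_2,\qquad \norm{b_1}_1+\norm{b_2}_2\to0,\\
\norm{w'}_2\le C,\qquad 2\int_{\mathcal I}f(w)\dd s\to\vartheta .
\end{gathered}
\end{equation}
On $\{|s|>1/(2\eps)\}$, the energy of $w$ and the mean of $|w-\chi_0|$ tend to $0$. We may therefore shorten $\mathcal I$ so that \eqref{ode} persists and $|w-\chi_0|+|w'|\to0$ at both end points.

\emph{Step 3: Counting transitions.}
The function $H=\frac12|w'|^2-f(w)$ tends to $0$ at the end points, and $H'=w'(b_1+b_2)$. Since $|w'|^2\le C+2|H|$, it follows that $w'$ is uniformly bounded and that $H\to0$ uniformly.

Fix $a\in(0,\frac12)$. On each component of $\{|w|<1-a\}$ we have $|w'|^2=2f(w)+o(1)$, which is bounded away from $0$. So $w$ crosses $(-1+a,1-a)$ monotonically, and the component contributes $\int_{-1+a}^{1-a}\sqrt{2f}+o(1)$ to $2\int f(w)$. The number $N$ of components is thus bounded independently of $a$. It is odd if and only if $\chi_0$ jumps.

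On each of the $N+1$ remaining intervals there is a sign $\varsigma$ with $\varsigma w\geq1-a$. There $f'(w)(w-\varsigma)\geq f(w)\geq\frac14(w-\varsigma)^2$. Multiplying the equation in \eqref{ode} by $w-\varsigma$ and integrating by parts shows that $\int f(w)\le Ca+o(1)$ on this interval. Altogether, $|\vartheta-\sigma N|\le Ca+o(1)$. Letting $a\to0$ completes the proof.
\end{proof}

\section{Passage to the sharp-interface limit}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:lim}]
The power $\Pw$ is uniformly bounded on stable deformations. Thus \eqref{EDI} bounds $\int_\Omega e_k(t)\dd x$ for a.a.\ $t$, and by lower semicontinuity for all $t$. It also bounds the dissipation terms. The mean of $\psi_k$ is conserved, so Lemma~\ref{lem:bounds}(b) gives
\[
\int_0^T\!\!\int\norm\mu_{H^1}^2\dd\nu^k_t\dd t\le C
\]
for large $k$. In particular, $(\psi_k)$ is bounded in $H^1(0,T;H^1(\Omega)^*)$. By the compactness result recalled in Section~\ref{sec:prelim}, all $\psi_k(t)$ lie in a compact set $\mathcal C\subset L^2(\Omega)$. The Arzel\`a--Ascoli theorem yields a subsequence with $\psi_k\to\chi$ in $C([0,T];L^2(\Omega))$, and $\chi(t)\in BV(\Omega;\{\pm1\})$ for all $t$.

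We apply Lemma~\ref{lem:young} to the images of $\nu^k_t\dd t$ under $(t,y,\mu,\lambda)\mapsto(t,\psi_k(t),y,\lambda,\mu)$. The arguments of Step~3 in Section~\ref{sec:discrete} apply with \eqref{EDI} in place of \eqref{dEDI}. They give a limit $\nu_t\dd t$ with the properties (ii)--(iv).

It remains to prove (i). Almost every point $(t,y,\mu,\lambda)$ of the limit measure is the limit of $\eps_k$-states $(y_k,\mu_k,\lambda_k)$ for $(t_k,\psi_k(t_k))$, with $t_k\to t$ and $\mu_k$ bounded in $H^1(\Omega)$. We now write $\psi_k$ for $\psi_k(t_k)$. These functions converge to $\chi(t)$ in $L^2$ and are bounded in $L^\infty$ by Lemma~\ref{lem:bounds}(a). By Lemma~\ref{lem:comp}(b), $y$ is stable for $(t,\chi(t))$, and $\Sigma(F_k,\psi_k)$ and $\partial_\psi W(F_k,\psi_k)$ converge in $L^1(\Omega)$.

By the Hahn--Banach theorem, the expression inside the absolute value in \eqref{config} equals $\int\tilde r_k\cdot X\dd x$ for some $\tilde r_k$ with $|\tilde r_k|\le\delta|\nabla y_k|$. Hence \eqref{AC} and \eqref{stress} hold in $\Omega$ with
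\[
h_k=\mu_k-\partial_\psi W(F_k,\psi_k),\qquad G_k=\psi_k\mu_kI-\Sigma(F_k,\psi_k),\qquad r_k=-\psi_k\nabla\mu_k-\tilde r_k .
\]
The first two sequences are equi-integrable, and the third is bounded in $L^1$. By Theorem~\ref{thm:int}, $\lambda$ is an integral interface for $\chi(t)$, and $K_k\dd x\wto(I-n\otimes n)\lambda$. All terms in \eqref{config} now converge. Thus $(y,\mu,\lambda)$ is a $0$-state for $(t,\chi(t))$.

For the last assertion, choose $\psi_k^0\to\chi^0$ in $L^2$ with interfacial energies tending to $\sigma\Hd(\Omega\cap\partial^*\{\chi^0=1\})$. The minimal elastic energies converge by Lemma~\ref{lem:comp}(b) with $\delta=0$. The first part of the theorem therefore applies to the solutions given by Theorem~\ref{thm:ex}.
\end{proof}

\end{document}
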